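\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}^2}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lda}{\lambda}
\newcommand{\f}{\frac}
\newcommand{\wt}{\widetilde}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Logarithmic monotonicity and energy quantization]{Logarithmic monotonicity and energy quantization for Ginzburg--Landau solutions in three dimensions}
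\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider arbitrary solutions of the complex Ginzburg--Landau equation in dimension three. Combining a pinching and covering analysis with a virial inequality, we show that the energy in $B_r$ divided by $r\log r$ is almost nondecreasing. It follows that the density at infinity of every entire solution exists and is an integer or infinite. Critical points with logarithmic energy satisfy sharp estimates down to the vortex core, including an $L^{2,\infty}$ gradient bound.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Ginzburg--Landau model}
For $\va>0$ and a complex-valued map $u$ on a domain $\Omega\subset\R^3$, the Ginzburg--Landau energy is
$$
E_\va(u,\Omega):=\int_\Omega\Big(\f12|\na u|^2+\f{W(u)}{\va^2}\Big)\ud x,\qquad W(u):=\f14(1-|u|^2)^2.
$$
Its critical points are smooth and solve $-\va^2\Delta u=(1-|u|^2)u$. A dilation reduces this equation to
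\begin{equation}\label{GL}\tag{GL}
-\Delta u=(1-|u|^2)u.
\end{equation}
We write $E:=E_1$ and $e(u):=\f12|\na u|^2+W(u)$. The basic solutions of \eqref{GL} are the straight vortices $V_d$, obtained by extending the planar radial solution of degree $d$ \cite{HH94} constantly in $x_3$. They satisfy
$$
E(V_d,B_R)=2\pi d^2R\log R+O(R).
$$
Thus $R\log R$ is the natural growth rate, which corresponds to $E_\va=O(|\log\va|)$.

\subsection{Logarithmic energy regime}
In the plane, the energy of vortices is quantized. Brezis, Merle and Rivi\`ere \cite{BMR94} proved that an entire solution with finite potential satisfies $\int(1-|u|^2)^2=2\pi d^2$ for an integer $d$. Related results for families of solutions are in \cite{BBH94,CM96}, and Lorentz space estimates are in \cite{ST08}.

In higher dimensions, critical points with $E_\va=O(|\log\va|)$ concentrate on a stationary rectifiable varifold \cite{LR01,BBO01}, and their total potential energy is locally bounded \cite{BOS05}. Pigati and Stern \cite{PS23} showed that the density of this varifold lies in $\{1\}\cup[2,\infty)$. Using the helical solutions of \cite{DDMR22}, they also showed that every such value occurs, so quantization fails for families. For a single entire solution in $\R^3$, they proved that $\limsup E(u,B_R)/(R\log R)<2\pi$ forces $u$ to be constant. For minimizers this is due to Sandier and Shafrir \cite{SS17}. Uniform estimates for minimizers of related functionals were recently obtained in \cite{CFW26a,CFW26b}.

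For general solutions, the available monotonicity formula says that $r^{-1}E(u,B_r)$ is nondecreasing. From $E(u,B_R)\le MR\log R$ it yields only $E(u,B_r)\le Mr\log R$, which carries no information on a fixed ball as $R\to\infty$. Caselli and Picenni \cite{CP25} point out this obstacle in their construction of a saddle solution. To our knowledge, the following two questions have remained open.
\begin{enumerate}
\item Does the natural energy bound pass from a large ball to all smaller balls?
\item Does an entire solution have a definite growth rate, and is this rate quantized?
\end{enumerate}

\subsection{Main results}
We answer both questions affirmatively in dimension three. No minimality, stability, symmetry or smallness is assumed.

\begin{thm}\label{main}
For $M,\delta>0$ there is $\Lambda=\Lambda(M,\delta)>1$ with the following property. If $R\ge\Lambda$ and $u$ solves \eqref{GL} in $B_R\subset\R^3$ with $E(u,B_R)\le MR\log R$, then
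$$
\f{E(u,B_r)}{r\log r}\le\f{E(u,B_R)}{R\log R}+\delta\qquad\text{for all }r\in[\Lambda,R].
$$
\end{thm}

The next statement is a three-dimensional counterpart of \cite{BMR94}.

\begin{thm}\label{quant}
For every solution $u:\R^3\to\mathbb C$ of \eqref{GL}, the limit
$$
\Theta(u):=\lim_{R\to\infty}\f{E(u,B_R)}{2\pi R\log R}
$$
exists and belongs to $\{0,1,2,\dots\}\cup\{\infty\}$. It is finite if and only if $\int_{B_R}(1-|u|^2)^2=O(R)$.
\end{thm}

\begin{rem}\label{limits}
Suppose that $u_i$ solves \eqref{GL} in $B_{R_i}$, where $R_i\to\infty$, and that $E(u_i,B_{R_i})/(2\pi R_i\log R_i)\to\theta<\infty$. By Lemma \ref{apriori} and the two theorems, a subsequence converges locally smoothly to an entire solution $u$ with $\Theta(u)\le\lfloor\theta\rfloor$. This removes the obstacle described in \cite{CP25}, with no loss in the constant.
\end{rem}

\begin{rem}
The proof uses that the spheres $\pa B_r$ are two-dimensional. We make no claim in dimensions $n\ge4$.
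\end{rem}

Set $\Bad(u):=\{|u|\le\f12\}$ and $ju:=u^1\na u^2-u^2\na u^1$. We obtain the following uniform estimates, whose optimality is discussed in Section \ref{sharp}.

\begin{cor}\label{unif}
Let $\va\in(0,\f12)$, and let $u_\va$ be a critical point of $E_\va$ in $B_2\subset\R^3$ with $E_\va(u_\va,B_2)\le M|\log\va|$. There is $C=C(M)$ such that the following hold for $x\in B_1$ and $\va\le r\le\f12$.
\begin{enumerate}
\item $E_\va(u_\va,B_r(x))\le Cr\log(2r/\va)$.
\item $\int_{B_r(x)}\va^{-2}W(u_\va)\le Cr$, and this integral is at least $r/C$ if $x\in\Bad(u_\va)$.
\item $\cL^3(B_r(\Bad(u_\va)\cap B_1))\le Cr^2$.
\item $\|\na u_\va\|_{L^{2,\infty}(B_1)}\le C(1+\|ju_\va\|_{L^1(B_2)})$.
\end{enumerate}
\end{cor}

\subsection{Difficulties and strategies}
Our starting point is the scheme of Fu, Wang and Wang \cite{FWW25} for Landau--de Gennes minimizers with bounded energy, which builds on \cite{NV18}. Where a monotone quantity is pinched, the bad set is confined to a small region. The energy bounds the number of balls needed to cover it, and one then sums over dyadic layers around it.

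Here the monotone quantity $\phi(\tau)\approx e^{-\tau}E(u,B_{e^\tau})$ is unbounded. At most radii, however, its derivative is of order one while $\phi$ is of order $\tau$. This relative pinching confines the bad set near the sphere $\pa B_{e^\tau}$ to boundedly many thin radial cones. Each layer around them contributes $\pi\sum\kappa^2$ to $\phi$, where the $\kappa$ are the degrees of the vortex clusters seen at that scale.

The main difficulty is to compare this sum with $\phi'$. An inequality $\tau\phi'\ge c\phi$ with $c<1$ would not suffice. The potential alone does not give $c=1$, because filaments may wind around each other. We use a virial identity for the second moment of a cluster. Positivity of this moment shows that the potential and the radial energy together are at least $\pi\kappa^2$. A second difficulty is that the errors are not summable over scales. We overcome it by noting that $\sum\kappa^2$ is an even integer. This makes $\phi(\tau)/\tau$ increase by a definite amount whenever it is away from $2\pi\Z$.

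Slicing by a maximal function, the Hodge decomposition of the current, and the description of the slice energy by degrees come from \cite{LR01,BBO01,PS23}. Second moments of the energy were used for the planar parabolic equation in \cite{BOS07}. The new ingredients are Lemmas \ref{virial} and \ref{gap}.

\subsection{Organization of this paper}
Section \ref{pre} contains the monotonicity formula, the basic estimates, and the behavior of bad points near a pinched sphere. Section \ref{pf} contains the covering lemma, the virial inequality, and the proofs of the main results. Examples are given in Section \ref{sharp}.

\subsection{Notations and conventions}
\begin{itemize}
\item The positive constants $C,c$ are absolute unless a dependence is stated.
\item $B_r(A)$ is the $r$-neighborhood of $A$, and $D_s(a)$ is a geodesic disc in $\Ss$.
\item Products of values of $u$ and its derivatives are scalar products in $\mathbb C=\R^2$. Thus $(\na u\otimes\na u)_{ik}=\pa_iu\cdot\pa_ku$. We abbreviate $W=W(u)$.
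\item For $t\in\R$, $[t]$ is the largest element of $2\pi\Z$ not exceeding $t$.
\item For $q\in\Z_+$ and $\ell=e^{-q}$, we set $\eta_q(t):=\f3{2\ell}(1-|t|/\ell)_+^2$. This function has integral one.
\end{itemize}

\section{Preliminary}\label{pre}

\subsection{Monotonicity formula}
Let $u$ solve \eqref{GL} in a ball centered at the origin. For $\theta\in\Ss$, put $w(\tau,\theta):=u(e^\tau\theta)$ and $U:=e^{2\tau}W(w)$. Derivatives of $w$ other than $w_\tau$ are taken on $\Ss$. Define
\begin{gather*}
\wt e:=\tfrac12|\na w|^2+\tfrac12|w_\tau|^2+U,\qquad m:=\wt e-|w_\tau|^2,\qquad\gamma:=2U+|w_\tau|^2,\\
P:=w_\tau\cdot\na w,\qquad S:=\wt e\,\Id-\na w\otimes\na w,\qquad
\phi(\tau):=\int_{\Ss}m,\qquad g(\tau):=\int_{\Ss}\gamma.
\end{gather*}
Note that $\wt e=e^{2\tau}e(u)$ and $\operatorname{tr}S=\gamma$.

\begin{lem}
We have
\begin{equation}\label{laws}
\pa_\tau m=\dv P+\gamma,\qquad\pa_\tau P+P=\dv S.
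\end{equation}
In particular $\phi'=g\ge0$, and
\begin{equation}\label{phi}
\phi(\log r)=\int_{B_r}\f{2W+|\pa_ru|^2}{|x|}\ud x=\f1r\int_{B_r}(e(u)+2W).
\end{equation}
Moreover, for $r<R$,
\begin{equation}\label{compare}
\f{E(u,B_r)}r\le\phi(\log r)\le\int_{\pa B_r}e(u),\qquad\phi(\log r)\le\f{E(u,B_R)}{R-r}.
\end{equation}
\end{lem}
\begin{proof}
The equation reads $w_{\tau\tau}+w_\tau+\Delta w=e^{2\tau}DW(w)$. Multiplying it by $w_\tau$ and by $\na w$ gives \eqref{laws}. Integrating $\phi'=g$ and $(e^\tau\phi)'=e^\tau\int_{\Ss}(\wt e+2U)$ from $-\infty$ gives \eqref{phi}. The first chain in \eqref{compare} follows from \eqref{phi} and $m\le\wt e$. For the last inequality, integrate $\phi(\log r)\le\phi(\log\rho)\le\int_{\pa B_\rho}e(u)$ over $\rho\in(r,R)$.
\end{proof}

The first chain in \eqref{compare} also shows that $r^{-1}E(u,B_r)$ is nondecreasing.

\subsection{Regularity and clearing-out}
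The following bounds are standard; compare \cite[Section 2]{PS23}. Write $f:=1-|u|^2$.

\begin{lem}\label{apriori}
There is an absolute $R_0$ such that every solution of \eqref{GL} in $B_R$, $R\ge R_0$, satisfies
$$
|u|+|\na u|\le C,\qquad|\na u|^2\le2f+CR^{-2}\qquad\text{in }B_{3R/4}.
$$
For $x\in B_{R/2}$ we also have $\int_{B_1(x)}|\na f|^2\le C\int_{B_2(x)}W+CR^{-4}$.
\end{lem}
\begin{proof}
We have $\Delta f=2|u|^2f-2|\na u|^2$. Hence $\Delta(-f)\ge2f^2$ where $f<0$, and the Keller--Osserman estimate bounds $|u|$ in $B_{15R/16}$. Interior estimates then bound $|\na u|$ in $B_{7R/8}$.

Let $Q:=|\na u|^2-2f$. Since $\Delta|\na u|^2\ge-2f|\na u|^2$, we get $\Delta Q\ge2|\na u|^2+2|u|^2Q$. Where $Q>0$, either $|\na u|^2\ge Q$ or $|u|>1$, so $\Delta Q\ge2Q$ there. The maximum principle gives $Q\le Ce^{-cR}$ in $B_{3R/4}$. Finally $|\Delta f|\le C|f|+CR^{-2}$, and the last claim is Caccioppoli's inequality.
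\end{proof}

We quote two results. The first is the clearing-out theorem of \cite{LR01,BBO01}. The second is from \cite{BOS05}. Both are recalled in \cite[Sections 1.2 and 2.1]{PS23}.

\begin{lem}\label{known}
Let $u$ solve \eqref{GL} in $B_\rho(x)$, where $\rho\ge2$.
\begin{enumerate}
\item If $x\in\Bad(u)$, then $E(u,B_\rho(x))\ge c\rho\log\rho$.
\item If $E(u,B_\rho(x))\le M\rho\log\rho$, then $\int_{B_{\rho/2}(x)}W\le C(M)\rho$.
\end{enumerate}
\end{lem}

\subsection{Decomposition of the current}
Let $u$ solve \eqref{GL} in $B_R$, $R\ge R_0$. Fix a smooth $\psi$ with $\psi(t)=1/t$ for $t\ge\f14$, and set
$$
J:=\psi(|u|^2)\,ju,\qquad\omega:=\curl J,\qquad Z:=W+|\na f|^2+R^{-4}.
$$
Outside $\Bad(u)$, the field $J$ is locally the gradient of the phase. So $\omega$ is supported in $\Bad(u)$, and it is bounded in $B_{R/2}$. Let $\mu$ be the restriction of $\cL^3$ to $\Bad(u)\cap B_{R/2}$, so that $\mu\le CW\cL^3$. Fix a cutoff $\chi\in C_c^\infty(B_{R/2},[0,1])$ with $\chi=1$ on $B_{R/4}$ and $|\na\chi|\le C/R$. With $G(x):=(4\pi|x|)^{-1}$, define
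\begin{equation}\label{v}
v:=\curl G*(\chi\omega),\qquad\text{so that}\qquad|v(x)|\le C\int\f{\ud\mu(y)}{|x-y|^2}.
\end{equation}

\begin{lem}\label{hodge}
In $B_{R/8}$ we have $J=v+b+h$, where
$$
|\na u\otimes\na u-J\otimes J|\le CZ,\qquad|h|\le CR^{-3}\int_{B_{R/2}}|ju|,
$$
and, for all $t\ge0$ and $k\in\{0,1,2\}$,
$$
\int\f{|b|^2}{(t+|x|)^k}\ud x\le C\int_{B_{R/2}}\f W{(t+|x|)^k}\ud x.
$$
\end{lem}
\begin{proof}
The equation gives $\dv ju=0$. The Helmholtz decomposition of $\chi J$ therefore gives $J=v+b+h$ with
$$
b:=-\na G*\dv\big(\chi(J-ju)\big),\qquad h:=\curl G*(\na\chi\times J)-\na G*(\na\chi\cdot ju).
$$
The bound on $h$ holds because $\na\chi=0$ in $B_{R/4}$. Next, $|J-ju|^2\le CW$, and the weights $(t+|x|)^{-k}$ belong to $A_2(\R^3)$ uniformly in $t$. The bound on $b$ is then the weighted Calder\'on--Zygmund inequality \cite[Chapter V]{Ste93}.

On $\Bad(u)$, the first estimate holds since $W\ge c$. Elsewhere
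$$
\na u\otimes\na u=|u|^2J\otimes J+\na|u|\otimes\na|u|,
$$
and $|f||J|^2\le C(W+R^{-4})$ by Lemma \ref{apriori}.
\end{proof}

\begin{lem}\label{near}
Let $\lda\ge1$. Suppose that $\mu(\{x:||x|-r|<\rho\})\le\lda\rho$ for $0<\rho\le r/2$. Then, for $2\le\rho_1\le r/4$,
$$
\int_{\pa B_r}\Big(\int_{B_{\rho_1}(x)}\f{\ud\mu(y)}{|x-y|^2}\Big)^2\le C\lda^2\log\rho_1.
$$
\end{lem}
\begin{proof}
The inner integral is at most $4\sum_kF_k(x)$, where $F_k(x):=4^{-k}\mu(B_{2^k}(x))$ and $k\in\Z$ satisfies $2^k\le2\rho_1$. On $\pa B_r$ we have $\|F_k\|_{L^1}\le C\lda2^k$ by Fubini's theorem, and $\|F_k\|_{L^\infty}\le C\min\{2^k,\lda2^{-k}\}$. Now sum $\int F_kF_l\le\|F_k\|_{L^1}\|F_l\|_{L^\infty}$ over $k\le l$.
\end{proof}

\subsection{Bad points near a pinched sphere}\label{setting}
From here through Proposition \ref{key}, we assume that $u$ solves \eqref{GL} in a neighborhood of $\overline B_R$, where
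$$
R=e^T,\qquad\phi(T)\le MT,\qquad M\ge1.
$$
Put $Y:=Z+|\pa_ru|^2+|b+h|^2$ in $B_{R/8}$, $Y:=W$ in $B_R\setminus B_{R/8}$, and $Y:=0$ elsewhere. Let $\nu(\tau):=\int_{\pa B_{e^\tau}}Y$. By \eqref{phi} and Lemmas \ref{apriori} and \ref{hodge},
\begin{equation}\label{total}
\int_\R\nu\ud\tau=\int\f Y{|x|}\ud x\le CMT,
\end{equation}
and
\begin{equation}\label{tensor}
|\na u\otimes\na u-v\otimes v|+W\le C(Y+|v|Y^{1/2})\qquad\text{in }B_{R/8}.
\end{equation}

\begin{defn}
Let $\lda\ge1$. A number $\tau_0\in[T/2,T-5]$ is \emph{$\lda$-pinched} if
$$
\int_{\tau_0-\ell}^{\tau_0+\ell}\nu\ud\tau\le\lda\ell\qquad\text{for all }\ell>0.
$$
\end{defn}

Fix such a $\tau_0$ and a parameter $\sigma\in(0,\f14)$, and set
$$
r:=e^{\tau_0},\qquad s_0:=e^{\sigma T}/r,\qquad\alpha:=T^{-1/4}.
$$
We take $T$ large in terms of $M$, $\lda$, $\sigma$ and an integer $L$ introduced below. The symbol $o(1)$ refers to $T\to\infty$ with these four parameters fixed. It is uniform in all other choices.

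On $[\tau_0-1,\tau_0+1]$ we have $g\le2\nu$ and $\int_{\Ss}\wt e\le MT+\nu$. Continuity gives $\nu(\tau_0)\le\lda$. Hence, for $0<\ell\le1$,
\begin{equation}\label{slab}
\int_{\tau_0-\ell}^{\tau_0+\ell}g\le2\lda\ell,\qquad
\int_{\tau_0-\ell}^{\tau_0+\ell}\!\int_{\Ss}\wt e\le CMT\ell,\qquad
\int_{\Ss}\wt e(\tau_0)\le2MT.
\end{equation}
Pinching also gives the hypothesis of Lemma \ref{near}, with $C\lda$ in place of $\lda$, and $\mu(B_{e^kr})\le C\lda ke^kr$ for integers $k\ge1$. Summing over dyadic annuli, we obtain, for $x\in\pa B_r$ and $0<\rho\le r$,
\begin{equation}\label{tail}
\mu(B_\rho(x))\le C\lda\rho,\qquad\int_{|y-x|\ge\rho}\f{\ud\mu(y)}{|x-y|^2}\le\f{C\lda}\rho.
\end{equation}

The next lemma says that a bad point forces another one much closer to $\pa B_r$, in almost the same direction.

\begin{lem}\label{descent}
Let $s_0\le s\le\f12$, and let $e^\tau\theta\in\Bad(u)$ with $|\tau-\tau_0|\le s$. Then
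\begin{equation}\label{heavy}
\int_{D_{2\alpha s}(\theta)}\wt e(\tau_0)\ge c\sigma T.
\end{equation}
Moreover, there is $e^{\tau'}\theta'\in\Bad(u)$ with $|\tau'-\tau_0|\le4\alpha s$ and $\dist(\theta',\theta)\le4\alpha s$.
\end{lem}
\begin{proof}
Choose a cutoff $\zeta$ on $\Ss$ that equals one on $D_{\alpha s}(\theta)$, is supported in $D_{2\alpha s}(\theta)$, and satisfies $|\na\zeta|\le C/(\alpha s)$. Apply Lemma \ref{known}(1) at $e^\tau\theta$ with $\rho=\alpha se^\tau/4$. Since $\log\rho\ge\sigma T/2$, we get
$$
\f1{2\alpha s}\int_{\tau-\alpha s}^{\tau+\alpha s}\!\int_{\Ss}\zeta\wt e\ge c\sigma T.
$$
By \eqref{slab}, the same average of $\zeta|w_\tau|^2$ is at most $C\lda/\alpha=o(T)$. So some $\tau_1$ with $|\tau_1-\tau_0|\le2s$ satisfies $\int\zeta m(\tau_1)\ge c\sigma T$. By \eqref{laws}, \eqref{slab} and the Cauchy--Schwarz inequality,
$$
\Big|\int\zeta m(\tau_1)-\int\zeta m(\tau_0)\Big|
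\le\int_{\tau_0-2s}^{\tau_0+2s}\!\int_{\Ss}\Big(\f{C|w_\tau||\na w|}{\alpha s}+\gamma\Big)
\le\f{C\sqrt{\lda MT}}\alpha+C\lda=o(T).
$$
This proves \eqref{heavy}.

If the second claim failed, the set $rD_{2\alpha s}(\theta)\subset\pa B_r$ would be at distance at least $c\alpha sr$ from $\Bad(u)$. By \eqref{v} and \eqref{tail}, $|v|\le C\lda/(\alpha sr)$ on this set. Then \eqref{tensor} and $\nu(\tau_0)\le\lda$ would bound the left side of \eqref{heavy} by $C\lda^2$, which is impossible for large $T$.
\end{proof}

\section{Proof of main theorems}\label{pf}

\subsection{Covering lemmas}
We keep the setting of Section \ref{setting}.

\begin{lem}\label{cover}
There are points $a_1,\dots,a_N\in\Ss$, with $0\le N\le CM/\sigma$, such that the function $d(\theta):=\min\{1,\dist(\theta,a_1),\dots,\dist(\theta,a_N)\}$ satisfies
\begin{equation}\label{cones}
d(\theta)\le12\alpha\max\{|\tau-\tau_0|,s_0\}\qquad\text{if }e^\tau\theta\in\Bad(u),\ |\tau-\tau_0|\le\tfrac12.
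\end{equation}
Consequently,
\begin{equation}\label{vbound}
r|v(r\theta)|\le C\lda/d(\theta)\qquad\text{if }d(\theta)\ge s_0.
\end{equation}
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of $\theta$ such that $e^\tau\theta\in\Bad(u)$ for some $\tau$ with $|\tau-\tau_0|\le s_0$. Let $\{a_i\}$ be a maximal $4\alpha s_0$-separated subset of $\Sigma$. The discs $D_{2\alpha s_0}(a_i)$ are disjoint, so \eqref{heavy} and \eqref{slab} bound $N$.

Take a bad point as in \eqref{cones}. Apply Lemma \ref{descent} repeatedly, each time with $s$ equal to the current value of $|\tau-\tau_0|$, until this value is at most $s_0$. The process ends at a direction in $\Sigma$. The angular displacements form a geometric series with sum at most $8\alpha|\tau-\tau_0|$. This gives \eqref{cones}.

If $d(\theta)\ge s_0$, then \eqref{cones} shows that $\dist(r\theta,\Bad(u))\ge c\,r\,d(\theta)$. So \eqref{vbound} follows from \eqref{v} and \eqref{tail}.
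\end{proof}

We call an integer $q$ a \emph{neck} if $\ell:=e^{-q}$ satisfies
$$
Ts_0\le\ell\le T^{-2}\qquad\text{and}\qquad\dist(a_i,a_k)\notin[\ell/T,T\ell]\quad\text{for all }i,k.
$$
Among the integers $q\ge0$ with $e^{-q}\ge s_0$, at most $C(N^2+1)\log T$ are not necks. At a neck, the points $a_i$ split into clusters of diameter less than $\ell/T$, at mutual distances greater than $T\ell$. Let $\mathcal C_q$ consist of one point from each cluster.

By \eqref{cones}, $w(\tau_0,\cdot)$ has no zeros outside the disjoint discs $D_\ell(a)$, $a\in\mathcal C_q$. Let $\kappa_a$ be its degree on $\pa D_\ell(a)$. These degrees add up to zero, and $\kappa_a^2\equiv\kappa_a\pmod 2$. Therefore
\begin{equation}\label{even}
n_q:=\pi\sum_{a\in\mathcal C_q}\kappa_a^2\in2\pi\Z.
\end{equation}

\begin{lem}\label{blowup}
Let $q$ be a neck and $a\in\mathcal C_q$. Rotate so that $a=e_3$, and let $\vartheta$ be the angle around the $x_3$-axis. Then $|\kappa_a|\le C\lda$. On each fixed compact set disjoint from this axis,
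$$
r\ell\,v(ra+r\ell x)=\kappa_a\na\vartheta(x)+o(1).
$$
\end{lem}
\begin{proof}
Consider any sequence of such configurations with $T\to\infty$. Set $\hat\omega(x):=(r\ell)^2(\chi\omega)(ra+r\ell x)$. By \eqref{tail}, for fixed $K\ge1$,
$$
\int_{B_K}|\hat\omega|\le C\lda K,\qquad\int_{|x|\ge K}\f{|\hat\omega|}{|x|^2}\le\f{C\lda}K.
$$
In $B_K$ the field $\hat\omega$ is divergence free. By \eqref{cones}, its support in $B_K$ lies within $o(1)$ of the axis. Stokes' theorem shows that its flux through each disc $\{x_1^2+x_2^2<1,\ x_3=t\}$, $|t|\le1$, equals $2\pi\kappa_a$. In particular $|\kappa_a|\le C\lda$.

Along a subsequence, $\kappa_a$ is constant and $\hat\omega$ converges to a divergence-free vector measure supported on the axis. Test this measure with gradients of functions that equal $x_1\xi(x_3)$, $x_2\xi(x_3)$ or $\xi(x_3)$ near the axis, where $\xi\in C_c^\infty(\R)$. It follows that the measure is a constant multiple of $e_3\mathcal H^1$ on the axis, and the flux identifies the constant as $2\pi\kappa_a$.

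The tail bound lets us pass to the limit in $\curl G*\hat\omega$, locally uniformly away from the axis. The limit is $\kappa_a\na\vartheta$. Since the sequence was arbitrary, the lemma follows.
\end{proof}

\subsection{The virial inequality}

\begin{lem}\label{virial}
Let $q$ be a neck, $a\in\mathcal C_q$, and $L\in\Z_+$. Then
$$
\pi\kappa_a^2\le\int\eta_q(\tau-\tau_0)\int_{D_\ell(a)}\gamma\ud\theta\ud\tau+C\lda^2L^{-1/2}+o(1).
$$
\end{lem}
\begin{proof}
Write $\eta(\tau):=\eta_q(\tau-\tau_0)$, $t:=\dist(\theta,a)$ and $\wt Y:=e^{2\tau}Y$. The regions
$$
\mathcal A_s:=\{|\tau-\tau_0|<\ell,\ s/2<t<s\},\qquad s=2^{-k}\ell,\quad L\le k<2L,
$$
are disjoint. By pinching, we can fix one of these radii $s$ such that
\begin{equation}\label{small}
\int_{\mathcal A_s}\eta\wt Y\le C\lda/L.
\end{equation}
Fix a smooth $\zeta_0\ge0$ with $\zeta_0(z)=z^2/2$ for $z\le\f12$ and $\zeta_0(z)=0$ for $z\ge1$. Set $\zeta:=s^2\zeta_0(t/s)$ and
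$$
I(\tau):=\int_{\Ss}\zeta m,\qquad H(\tau):=\int_{\Ss}\zeta\gamma,\qquad X(\tau):=\int_{\Ss}\na^2\zeta:S.
$$
By \eqref{laws}, $I'-H=-\int\na\zeta\cdot P$, and hence $(\pa_\tau+1)(I'-H)=X$. Therefore
\begin{equation}\label{vir}
\int\eta X=\int(\eta''-\eta')I+\int(\eta'-\eta)H,\qquad
\eta''=3\ell^{-3}\mathbf 1_{\{|\tau-\tau_0|<\ell\}}-6\ell^{-2}\delta_{\tau_0}.
\end{equation}

\emph{Lower bound for $\int\eta X$.} The negative part of $\eta''$ sits only on the pinched sphere, where we can bound $I$ from above. The disc $\{t\le2\ell/T\}$ contributes at most $CM\ell^2/T$ to $I(\tau_0)$, by \eqref{slab}. On the rest of the support of $\zeta$ we have $d\ge t/2\ge s_0$ and $\zeta\le Ct^2$. Using \eqref{vbound}, \eqref{tensor} and $\nu(\tau_0)\le\lda$, we get
$$
I(\tau_0)\le C\lda^2s^2+CM\ell^2/T.
$$
For every $\tau$ we have $I\ge-Cs^2g$, because $m\ge-\gamma$. Thus \eqref{slab} gives
$$
\int\eta''I\ge-C\lda^2s^2/\ell^2-o(1).
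$$
Since $|\eta|+|\eta'|\le C\ell^{-2}$, the other terms in \eqref{vir} are at most $C(MT+\lda)\ell$ in absolute value. This is $o(1)$ because $\ell\le T^{-2}$. Hence
\begin{equation}\label{lower}
\int\eta X\ge-C\lda^24^{-L}-o(1).
\end{equation}

\emph{Upper bound for $\int\eta X$.} On $\{t\le s/2\}$ we have $\na^2\zeta=\Id+O(s^2)$, so $\na^2\zeta:S=\gamma+O(s^2\wt e)$. The error integrates to $O(MT\ell^2)=o(1)$.

On $\mathcal A_s$ we have $|\na^2\zeta|\le C$. Let $\xi$ be the tangential part of $e^\tau v$. By \eqref{tensor},
$$
S=\tfrac12|\xi|^2\Id-\xi\otimes\xi+O\big(\wt Y+e^\tau|v|\wt Y^{1/2}\big).
$$
By Lemma \ref{blowup}, $\int_{\mathcal A_s}\eta e^{2\tau}|v|^2\le C\lda^2$. So by \eqref{small} the error contributes at most $C\lda^2L^{-1/2}$. The same lemma allows us to replace $\xi$ by the azimuthal field of size $\kappa_a/t$, and the spherical metric by the flat one, at the cost of $o(1)$. As $\int\eta=1$, the main term is
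$$
\int_{s/2}^s\f{\kappa_a^2}{2t^2}\Big(\zeta_{tt}-\f{\zeta_t}t\Big)2\pi t\ud t
=\pi\kappa_a^2\,\f{\zeta_t}t\bigg|_{t=s/2}^{t=s}=-\pi\kappa_a^2.
$$
Since $\gamma\ge0$, we conclude that
$$
\int\eta X\le\int\eta\int_{D_\ell(a)}\gamma-\pi\kappa_a^2+C\lda^2L^{-1/2}+o(1).
$$
Comparing with \eqref{lower} proves the lemma.
\end{proof}

We now sum over the layers around the points $a_i$. Write $g_q:=g*\eta_q$.

\begin{prop}\label{key}
Let $M\ge1$ and $\beta\in(0,1)$. If $T$ is large in terms of $M$ and $\beta$, and $\phi(T)\le MT$, then there is a measurable set $\mathcal G\subset[T/2,T-5]$ with $|[T/2,T]\setminus\mathcal G|\le\beta T$ such that
$$
\phi(\tau_0)\le\sum_{q=1}^{\lfloor T\rfloor}[g_q(\tau_0)+\beta]+\beta T\qquad\text{for all }\tau_0\in\mathcal G.
$$
\end{prop}
\begin{proof}
Let $\mathcal G$ be the set of $\lda$-pinched numbers. By \eqref{total} and the weak $(1,1)$ maximal inequality, $|[T/2,T]\setminus\mathcal G|\le CMT/\lda+5$. Fix $\lda=\lda(M,\beta)$ so that this is at most $\beta T$ for large $T$.

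Let $\tau_0\in\mathcal G$. We estimate $\f12\int_{\pa B_r}|v|^2$ by dividing $\Ss$ into the layers $\{e^{-q-1}<d\le e^{-q}\}$ with $q\ge0$ and $e^{-q-1}\ge s_0$, and a remainder contained in $\{d\le es_0\}$.
\begin{itemize}
\item By \eqref{vbound}, each layer contributes at most $C(N+1)\lda^2$. So the layers that are not necks contribute $o(T)$ in total.
\item A neck layer lies in the union of the annuli $\{\ell/e<\dist(\theta,a)\le(1+1/T)\ell\}$, $a\in\mathcal C_q$. By Lemma \ref{blowup}, it contributes at most $n_q+o(1)$.
\item On the remainder, split the integral in \eqref{v} at distance $\rho_1:=rs_0=e^{\sigma T}$. By Lemma \ref{near}, the near part contributes at most $C\lda^2\sigma T$. By \eqref{tail}, the far part is at most $C\lda/\rho_1$ on a set of area at most $CN\rho_1^2$.
\end{itemize}
In particular $\int_{\pa B_r}|v|^2=O(T)$. Together with \eqref{compare}, \eqref{tensor} and $\nu(\tau_0)\le\lda$, this gives
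$$
\phi(\tau_0)\le\sum_{q\text{ neck}}n_q+C\lda^2\sigma T+o(T).
$$
Fix $\sigma$ with $C\lda^2\sigma\le\beta/2$. Summing Lemma \ref{virial} over the disjoint discs $D_\ell(a)$, we get
$$
n_q\le g_q(\tau_0)+CM\sigma^{-1}\lda^2L^{-1/2}+o(1).
$$
Choose $L$ and then $T$ so large that $n_q\le g_q(\tau_0)+\beta$. By \eqref{even}, $n_q\le[g_q(\tau_0)+\beta]$. Every neck lies in $[1,T]$ and all terms of the sum are nonnegative, so the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The integrality in Proposition \ref{key} produces a definite drop of $\phi(\tau)/\tau$ as $\tau$ decreases.

\begin{lem}\label{gap}
Let $A\in(0,\infty)\setminus2\pi\Z$. There is $\beta_0(A)\in(0,\f12)$ such that, for $0<\beta<\beta_0$ and $T\ge T_0(A,\beta)$, every solution of \eqref{GL} near $\overline B_{e^T}$ satisfies
$$
\phi(T)\le(A+\beta^2)T\quad\Longrightarrow\quad\phi((1-\beta)T)\le(A-\beta^2)(1-\beta)T.
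$$
\end{lem}
\begin{proof}
In this proof $C=C(A)$. Suppose that the hypothesis holds and the conclusion fails. Let $\mathcal I:=[(1-\beta)T,T]$ and $\|F\|:=|\mathcal I|^{-1}\int_\R|F|$. Then
$$
\|g\mathbf 1_{\mathcal I}\|\le A+2\beta,\qquad\phi\ge(A-C\beta)T\quad\text{on }\mathcal I.
$$
Apply Proposition \ref{key} with $M=A+1$ and with $\beta^2$ in place of $\beta$. The set $\mathcal G':=\mathcal G\cap[(1-\beta)T+1,T-1]$ satisfies $|\mathcal I\setminus\mathcal G'|\le2\beta|\mathcal I|$. Replace $g$ by $g\mathbf 1_{\mathcal I}$, which does not change $g_q$ on $\mathcal G'$. Set
$$
n:=\lfloor T\rfloor,\qquad k_q:=[g_q+\beta^2]\mathbf 1_{\mathcal G'},\qquad\bar g:=\f1n\sum_{q=1}^ng_q.
$$
We have
$$
\f1n\sum_{q=1}^nk_q\ge(A-C\beta)\mathbf 1_{\mathcal G'},\qquad
0\le k_q\le g_q+\beta^2\mathbf 1_{\mathcal I},\qquad\|g_q\|\le A+2\beta.
$$
Integration shows that these inequalities are almost equalities in $L^1$, namely
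\begin{equation}\label{equal}
\f1n\sum_{q=1}^n\|g_q-k_q\|\le C\beta,\qquad\|\bar g-A\mathbf 1_{\mathcal I}\|\le C\beta.
\end{equation}
By the first estimate, some integer $p\in[1,\sqrt\beta\,n]$ satisfies $\|g_p-k_p\|\le C\sqrt\beta$.

Since $\|\eta_p'\|_{L^1}=3e^p$, we have $\|\eta_q*\eta_p-\eta_p\|_{L^1}\le\min\{2,3e^{p-q}\}$. Consequently
$$
\|\bar g*\eta_p-g_p\|\le\f Cn\sum_{q=1}^n\min\{1,e^{p-q}\}\le C\sqrt\beta.
$$
Convolving the second estimate in \eqref{equal} with $\eta_p$ gives
$$
\|\bar g*\eta_p-A\mathbf 1_{\mathcal I}\|\le C\beta+C/|\mathcal I|.$$
For large $T$, the last three bounds yield $\|k_p-A\mathbf 1_{\mathcal I}\|\le C\sqrt\beta$. But $k_p$ takes values in $2\pi\Z$, so the left side is at least $\dist(A,2\pi\Z)>0$. This is impossible for small $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\delta<1$. Let $D:=E(u,B_R)/(R\log R)\le M$ and $T:=\log R-L_0$. Choose $L_0$ and then $\Lambda$ large in terms of $M$ and $\delta$. By \eqref{compare},
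$$
\phi(T)\le\f{D\log R}{1-e^{-L_0}}\le\Big(D+\f\delta4\Big)T.
$$
Fix a finite set $\mathcal F\subset(0,M+1]\setminus2\pi\Z$ that meets every closed subinterval of $[0,M+1]$ of length $\delta/4$. Pick $A\in\mathcal F\cap[D+\f\delta4,D+\f\delta2]$. Choose $\beta$ and $T_0$ that work in Lemma \ref{gap} for all elements of $\mathcal F$, with $\beta$ so small that $A/(1-\beta)\le A+\delta/2$. They depend only on $M$ and $\delta$.

By induction, $\phi(T_k)\le AT_k$ for every $T_k:=(1-\beta)^kT$ with $T_k\ge T_0$. Since $\phi$ is nondecreasing,
$$
\phi(\tau)\le\f{A\tau}{1-\beta}\le(D+\delta)\tau\qquad\text{for }T_0\le\tau\le T.
$$
By \eqref{compare}, this is the claim for $e^{T_0}\le r\le e^T$. For $e^T\le r\le R$ and large $\Lambda$, we have $E(u,B_r)/r\le D\log R\le(D+\delta)\log r$.
\end{proof}

\subsection{Proof of Theorem \ref{quant}}
Let $D:=\liminf_{R\to\infty}E(u,B_R)/(R\log R)$. If $D=\infty$, the limit exists. If $D<\infty$, apply Theorem \ref{main} along radii that realize the lower limit. It shows that the upper limit is at most $D+\delta$ for every $\delta>0$, so the limit again exists.

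Suppose $D<\infty$. By \eqref{compare}, used with $R/r$ fixed and arbitrarily large, $\phi(T)/T\to D$. If $D\notin2\pi\Z$, then Lemma \ref{gap} with $A=D$ gives $D\le D-\beta^2$, which is absurd. Hence $\Theta(u)=D/2\pi$ is an integer. Lemma \ref{known}(2) gives $\int_{B_R}W=O(R)$.

Conversely, assume $\int_{B_\rho}W\le K\rho$ for all $\rho\ge1$, and let constants depend on $K$. Fix $r_0\ge8$ and apply Lemma \ref{hodge} with $R$ much larger than $r_0$. By Lemma \ref{apriori}, $|\na u|^4\le CW+CR^{-4}$, so $|h|\le CR^{-1/2}$. The weight $(r_0+|x|)^{-2}$ gives $\int_{B_{2r_0}}|b|^2\le Cr_0$. Hence, for large $R$,
$$
\int_{B_{2r_0}}(Z+|b|^2+|h|^2)\le Cr_0,\qquad\mu(B_{3r_0})\le Cr_0.
$$
By Chebyshev's inequality and the maximal inequality, some $r\in(r_0,2r_0)$ satisfies both $\int_{\pa B_r}(Z+|b|^2+|h|^2)\le C$ and the hypothesis of Lemma \ref{near} with $\lda=C$. On $\pa B_r$, the part of the integral in \eqref{v} with $|x-y|\ge r/4$ is at most $C/r$. So $\int_{\pa B_r}|v|^2\le C\log r$. By \eqref{compare},
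$$
\f{E(u,B_r)}r\le\int_{\pa B_r}e(u)\le C\log r.
$$
As $r_0$ is arbitrary, $\Theta(u)<\infty$.\qed

\subsection{Proof of Corollary \ref{unif}}
Constants now depend on $M$. If $\va$ is bounded below, the claims follow from interior estimates. Otherwise set $R:=1/\va$ and $u(x):=u_\va(\va x)$. Apply Theorem \ref{main} with $\delta=1$ in the balls $B_{R/4}(x)$, $x\in B_{7R/4}$. Together with Lemmas \ref{apriori} and \ref{known}(2), it gives
\begin{equation}\label{frost}
E(u,B_\rho(x))\le C\rho\log(2+\rho),\qquad\int_{B_\rho(x)}W\le C\rho\qquad\text{for }0<\rho\le R/8.
\end{equation}
A finite covering handles the larger radii. This proves (1) and the upper bound in (2).

For the lower bound in (2), let $x\in\Bad(u)\cap B_R$. It suffices to treat $1\le\rho\le R/8$. For bounded $\rho$, the claim follows from $|\na u|\le C$. For large $\rho$, put $A:=\rho^{-1}\int_{B_\rho(x)}W$ and apply Lemma \ref{hodge} in $B_\rho(x)$. By \eqref{frost}, $|h|^2\le C\rho^{-2}\log\rho$ and
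$$
\int|v|^2\le C\iint\f{\ud\mu(y)\ud\mu(z)}{|y-z|}\le CA\rho\log\rho.
$$
For $t\in(0,\f18)$ with $t\rho\ge2$, Lemma \ref{known}(1) then gives
$$
ct\rho\log(t\rho)\le E(u,B_{t\rho}(x))\le C(A+t^3)\rho\log\rho+C.
$$
Fixing $t$ small and taking $\rho$ large, we get $A\ge c$.

By (2), a disjoint family of balls of radius $r$ centered in $\Bad(u_\va)\cap B_1$ has at most $C/r$ members. This proves (3).

For (4), apply Lemma \ref{hodge} in $B_{R/4}(x)$, $x\in B_R$. By \eqref{frost}, $\mu(B_\rho(y))\le C\rho$ for all $y$ and $\rho$, and $\mu(\R^3)\le CR$. As in \cite{Ada75}, split the integral in \eqref{v} at distance $\rho$. This gives $|v|\le C\rho\,\mathcal M\mu+C/\rho$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Optimizing in $\rho$, we get $|v|^2\le C\mathcal M\mu$, and so $\|v\|_{L^{2,\infty}}^2\le CR$. Moreover $\int_{B_{R/32}(x)}(Z+|b|^2)\le CR$. Therefore
$$
\|\na u\|^2_{L^{2,\infty}(B_{R/32}(x))}\le CR+CR^{-3}\Big(\int_{B_{2R}}|ju|\Big)^2.
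$$
Covering $B_R$ by such balls and scaling back proves (4).\qed

\section{Sharpness of the main results}\label{sharp}

The maps $u_\va(x):=V_1(x/\va)$ attain the rates in Corollary \ref{unif}(1)--(3) at points of the axis. Their currents are bounded in $L^1(B_2)$, and $|\na u_\va|\ge c/\dist(x,\R e_3)$ at distance at least $\va$ from the axis. So $L^{2,\infty}$ in (4) cannot be replaced by $L^{2,p}$ for any $p<\infty$.

The plane waves $u_\va=\sqrt{1-\va^2k^2}\,e^{ikx_1}$ with $k^2=|\log\va|$ have logarithmic energy, and $|\na u_\va|\to\infty$ uniformly. So the term $\|ju_\va\|_{L^1}$ in (4) cannot be dropped. In Theorem \ref{quant}, plane waves with a fixed $k\in(0,1)$ have $\Theta=\infty$, while $\Theta(V_d)=d^2$. We do not determine which other integers occur.

Finally, the inequality in Theorem \ref{main} cannot be reversed. Fix a non-integer $\theta>2$. After rescaling, \cite{PS23} provides solutions $u_i$ in balls $B_{R_i}$, with $R_i\to\infty$ and
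$$
\f{E(u_i,B_{R_i})}{2\pi R_i\log R_i}\to\theta.
$$
By Remark \ref{limits}, along a subsequence,
$$
\lim_{r\to\infty}\lim_{i\to\infty}\f{E(u_i,B_r)}{2\pi r\log r}\le\lfloor\theta\rfloor<\theta.
$$
For these solutions the normalized energy therefore increases by a definite amount between the core scale and the macroscopic scale.

\begin{thebibliography}{DDMR22}
\bibitem[Ada75]{Ada75} D. R. Adams, A note on Riesz potentials, \emph{Duke Math. J.} 42 (1975).
\bibitem[BBH94]{BBH94} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, 1994.
\bibitem[BBO01]{BBO01} F. Bethuel, H. Brezis and G. Orlandi, Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions, \emph{J. Funct. Anal.} 186 (2001).
\bibitem[BOS05]{BOS05} F. Bethuel, G. Orlandi and D. Smets, Improved estimates for the Ginzburg--Landau equation: the elliptic case, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 4 (2005).
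\bibitem[BOS07]{BOS07} F. Bethuel, G. Orlandi and D. Smets, Quantization and motion law for Ginzburg--Landau vortices, \emph{Arch. Ration. Mech. Anal.} 183 (2007).
\bibitem[BMR94]{BMR94} H. Brezis, F. Merle and T. Rivi\`ere, Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$, \emph{Arch. Ration. Mech. Anal.} 126 (1994).
\bibitem[CFW26a]{CFW26a} G. Canevari, H. Fu and W. Wang, Asymptotics of minimizers for Ginzburg--Landau-type functionals in high dimensions, arXiv:2605.04442.
\bibitem[CFW26b]{CFW26b} G. Canevari, H. Fu and W. Wang, Singular limits for three-dimensional global minimizers of Ginzburg--Landau-type functionals: uniform estimates and singular sets, arXiv:2606.27691.
\bibitem[CP25]{CP25} M. Caselli and N. Picenni, Saddle solution to the complex Ginzburg--Landau system in three dimensions, arXiv:2509.13935.
\bibitem[CM96]{CM96} M. Comte and P. Mironescu, Remarks on nonminimizing solutions of a Ginzburg--Landau type equation, \emph{Asymptotic Anal.} 13 (1996).
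\bibitem[DDMR22]{DDMR22} J. D\'avila, M. del Pino, M. Medina and R. Rodiac, Interacting helical vortex filaments in the three-dimensional Ginzburg--Landau equation, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem[FWW25]{FWW25} H. Fu, H. Wang and W. Wang, Improved convergence of Landau-de Gennes minimizers in the vanishing elasticity limit, arXiv preprint, July 2025.
\bibitem[HH94]{HH94} R.-M. Herv\'e and M. Herv\'e, \'Etude qualitative des solutions r\'eelles d'une \'equation diff\'erentielle li\'ee \`a l'\'equation de Ginzburg--Landau, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994).
\bibitem[LR01]{LR01} F.-H. Lin and T. Rivi\`ere, A quantization property for static Ginzburg--Landau vortices, \emph{Comm. Pure Appl. Math.} 54 (2001).
\bibitem[NV18]{NV18} A. Naber and D. Valtorta, Stratification for the singular set of approximate harmonic maps, \emph{Math. Z.} 290 (2018).
\bibitem[PS23]{PS23} A. Pigati and D. Stern, Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices, \emph{Ars Inveniendi Analytica} (2023), Paper No. 3.
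\bibitem[SS17]{SS17} E. Sandier and I. Shafrir, Small energy Ginzburg--Landau minimizers in $\R^3$, \emph{J. Funct. Anal.} 272 (2017).
\bibitem[ST08]{ST08} S. Serfaty and I. Tice, Lorentz space estimates for the Ginzburg--Landau energy, \emph{J. Funct. Anal.} 254 (2008).
\bibitem[Ste93]{Ste93} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\end{thebibliography}

\end{document}
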